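\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\BoA}{\mathbf{A}}
\newcommand{\BoC}{\mathbf{C}}
\newcommand{\BoN}{\mathbf{N}}
\newcommand{\BoQ}{\mathbf{Q}}
\newcommand{\BoU}{\mathbf{U}}
\newcommand{\BoV}{\mathbf{V}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\SA}{\mathscr{A}}
\newcommand{\SD}{\mathscr{D}}
\newcommand{\SL}{\mathscr{L}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\FS}{\mathfrak{S}}
\newcommand{\FT}{\mathfrak{T}}
\newcommand{\Fw}{\mathfrak{w}}
\newcommand{\Fl}{\mathfrak{l}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\HO}{\mathrm{H}}
\newcommand{\ev}{\mathrm{ev}}
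\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Quot}{\mathrm{Quot}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\mult}{\mathsf{m}}

\title[The CoHA of points on a Calabi--Yau threefold]{The cohomological Hall algebra of points on a Calabi--Yau threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the cohomological Hall algebra (CoHA) of zero-dimensional sheaves on every smooth quasi-projective Calabi--Yau threefold $X$, compact or not, for the product constructed by Kinjo, Park and Safronov. It is generated in length one, with explicit quadratic and cubic relations that involve only the cup product, the class $c_2(X)$ and the class of the diagonal. This proves a conjecture of Minets. The proof first identifies the cohomology sheaves of the sheafified CoHA by a rigidity argument, and then computes the one global correction on the Hilbert scheme of two points. We also prove that the nilpotent CoHA attached to a closed subset $Z\subseteq X$ is supercommutative exactly when the cup product on $\HO^*_Z(X)$ vanishes. Finally, we present the vanishing cycle cohomology of the Hilbert and Quot schemes of points on $X$ as an explicit cyclic module over the CoHA.
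\end{abstract}

\keywords{Cohomological Hall algebras, Calabi--Yau threefolds, Donaldson--Thomas theory, Hilbert schemes of points}
\subjclass[2020]{Primary 14N35; Secondary 14C05, 17B37}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Kontsevich and Soibelman \cite{KS} proposed that the vanishing cycle cohomology of the stack of coherent sheaves on a Calabi--Yau threefold should be an associative algebra, the cohomological Hall algebra (CoHA). They constructed its analogue for quivers with potential. For threefolds, the sheaf of vanishing cycles was built in \cite{BBDJS,BBBBJ}, and the product by Kinjo, Park and Safronov \cite{KPS}. This product is glued from local charts and comes with no formula.

The first case to understand is that of zero-dimensional sheaves. For $\BoA^3$, dimensional reduction identifies their CoHA with the CoHA of $\BoA^2$ introduced in \cite{SV}; see \cite{RSYZ} for the relation with the affine Yangian of $\mathfrak{gl}_1$. Davison \cite{Dav22} proved that it is the enveloping algebra of the following degeneration of $W^+_{1+\infty}$:
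\[
 \Fw=\mathrm{Span}_{\BoQ}\{w_{n,a}\colon n\geq1,\ a\geq0\},\qquad [w_{m,a},w_{n,b}]=(an-bm)\,w_{m+n,a+b-1}.
\]
Here $w_{n,a}$ has length $n$ and cohomological degree $2a-2$. Mellit, Minets, Schiffmann and Vasserot \cite{MMSV} gave generators and relations for the CoHA of points on a surface with pure cohomology. The corresponding threefold is the total space of the canonical bundle. Hennecart \cite{Hen} showed that the two nilpotent variants of the CoHA of $\BoA^2$ are commutative, by studying the commutator at the level of sheaves.

These computations rely on a quiver or on a surface, and neither is available for a threefold such as the quintic. What is known there concerns the additive structure: the motivic invariants of the Hilbert schemes of points were computed in \cite{BBS}, and a general cohomological integrality theorem is proved in \cite{BDIKP}. As for the product, Minets conjectured that a presentation modelled on that of \cite{MMSV} holds for every quasi-projective Calabi--Yau threefold. The conjecture is recorded in Davison's survey \cite{Dav26}, and we prove it here. To our knowledge, this is the first computation of the CoHA of points on an arbitrary compact Calabi--Yau threefold.

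\subsection{Main results}

\subsubsection{Generators and relations}
Let $X$ be a smooth connected quasi-projective complex threefold with a trivialization of its canonical bundle. We put $H=\HO^*(X)$ and $c_2=c_2(T_X)$, and we write $\Delta$ for the diagonal of $X\times X$ and for its class. Let $\FM_n$ be the stack of sheaves of length $n$ on $X$ and $\varphi_n$ its Donaldson--Thomas perverse sheaf, normalized as in Section~\ref{section:coha}. The CoHA of $X$ is
\[
 \CA_X=\bigoplus_{n\geq0}\CA_{X,n},\qquad \CA_{X,n}=\HO^*(\FM_n,\varphi_n).
\]
Since $\FM_1=X\times \mathrm{B}\BoC^*$, we have $\CA_{X,1}=H[u]$, with $\lambda u^a$ in degree $\deg\lambda+2a-2$.

Let $W^+(X)$ be the algebra generated by elements $T_a(\lambda)$ of degree $\deg\lambda+2a-2$, for $a\geq0$ and $\lambda\in H$, linear in $\lambda$, with the relations
\begin{equation}\tag{R1}\label{R1}
 [T_a(\lambda\mu),T_b(\nu)]=[T_a(\lambda),T_b(\mu\nu)],
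\end{equation}
\begin{equation}\tag{R2}\label{R2}
\begin{aligned}
 &\sum_{i=0}^3(-1)^i\binom3i[T_{a+3-i}(\lambda),T_{b+i}(\mu)]\\
 &\quad+[T_{a+1}(\lambda),T_b(c_2\mu)]-[T_a(\lambda),T_{b+1}(c_2\mu)]+\{T_a,T_b\}\bigl(\Delta_*(\lambda\mu)\bigr)=0,
\end{aligned}
\end{equation}
\begin{equation}\tag{R3}\label{R3}
 \sum_{\pi\in S_3}\bigl[T_{a_{\pi(1)}}(\lambda),[T_{a_{\pi(2)}}(\mu),T_{a_{\pi(3)}+1}(\nu)]\bigr]=0.
\end{equation}
Here $\{T_a,T_b\}(\nu'\otimes\nu'')=T_a(\nu')T_b(\nu'')+T_b(\nu')T_a(\nu'')$.

\begin{theorem}\label{theorem:presentation}
The assignment $T_a(\lambda)\mapsto\lambda u^a$ extends to an isomorphism of graded algebras
\[
 W^+(X)\cong\CA_X.
\]
\end{theorem}

The relations are written in our own normalization. Exchanging subsheaves and quotients in the product changes the sign of the last term of \eqref{R2}, and so does the substitution $T_a\mapsto(-1)^aT_a$. The proof also shows that one may permute $\lambda,\mu,\nu$ along with the $a_i$ in \eqref{R3}, with Koszul signs, without changing the algebra.

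When $X$ is projective, $\CA_X$ therefore depends only on the underlying oriented smooth manifold, since $p_1(X)=-2c_2$. In particular it is invariant under deformations of $X$.

\subsubsection{Nilpotent CoHAs}
For a closed subset $Z\subseteq X$, let $\CA_X^Z$ be the CoHA of sheaves set-theoretically supported on $Z$ (Section~\ref{subsection:product}). Thus $\CA_X^X=\CA_X$. The cup product makes $\HO^*_Z(X)$ a graded-commutative algebra, in general without unit.

\begin{theorem}\label{theorem:nilpotent}
The algebra $\CA_X^Z$ has a filtration such that
\[
 \Gr\,\CA_X^Z\cong\BoU\bigl(\Fw\otimes\HO^*_Z(X)\bigr).
\]
It is supercommutative if and only if the cup product on $\HO^*_Z(X)$ is zero.
\end{theorem}

The criterion holds whenever $\dim Z\leq1$, and also when $Z$ is a smooth surface with trivial normal bundle, such as a smooth fibre of a K3 fibration. A line and a plane in $\BoA^3$ correspond under dimensional reduction to the two commutativity theorems of \cite{Hen}. The proof constructs elements $\beta_{n,a}(\lambda)\in\CA_X^Z$ lifting $w_{n,a}\otimes\lambda$, so that their ordered monomials form a basis.

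\subsubsection{Hilbert and Quot schemes}
Let $E$ be a vector bundle of rank $r\geq1$ on $X$. The scheme $\Quot^n(E)$ of quotients of length $n$ is smooth over $\FM_n$, of relative dimension $nr$. The pullback of $\varphi_n[nr]$ is its Donaldson--Thomas sheaf $\varphi_{E,n}$ (see \cite{RiSa} for the underlying d-critical structure). We put
\[
 \BoV(E)=\bigoplus_{n\geq0}\HO^*(\Quot^n(E),\varphi_{E,n}).
\]

\begin{theorem}\label{theorem:quot}
The pullback map $\CA_X\to\BoV(E)$ is surjective, and its kernel is the left ideal generated by the elements
\[
 \sum_{i=0}^r(-1)^i\,T_{a+r-i}\bigl(c_i(E)\lambda\bigr),\qquad a\geq0,\ \lambda\in H.
\]
The ordered monomials in the $\beta_{n,a}(\lambda)$ with $0\leq a<nr$ give a basis of $\BoV(E)$. If $X$ is projective, then $\BoV(E)$ is irreducible under the operators $T_a(\lambda)$ together with their adjoints for Verdier duality.
\end{theorem}

For $E=\mathcal{O}_X$, the theorem describes the vanishing cycle cohomology of the Hilbert schemes of points as the quotient of $W^+(X)$ by the left ideal generated by the $T_a(\lambda)$ with $a\geq1$. This is a threefold counterpart of the Fock space of Nakajima and Grojnowski \cite{Nak,Gro}. Each class $\lambda$ contributes $n$ generators of length $n$, which accounts for the exponents of the MacMahon function $\prod_n(1-q^n)^{-n}$ and lifts the formula of \cite{BBS} to a basis. We do not compute the commutators of the $T_a(\lambda)$ with their adjoints.

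\subsubsection{The method}
We never unwind the gluing in \cite{KPS}. The product of $n$ elements of length one is induced by an isomorphism whose source is a constant sheaf of rank one, so it is determined by $\varphi_n$ up to a scalar. Since $\BoU(\Fw)$ is generated in length one, this is enough to transport Davison's theorem to the stalks of the sheafified CoHA (Section~\ref{section:local}). In Section~\ref{section:pbw} we show that commutators of generators are supported on diagonals, and we prove Theorem~\ref{theorem:nilpotent}. The idea of treating commutators as morphisms of complexes and constraining them by their degree comes from \cite[Section~4]{Hen}. The classes $c_2$ and $\Delta$ are invisible on stalks. They appear in Section~\ref{section:relations}, through the blow-up of the diagonal of $X\times X$, and Theorem~\ref{theorem:presentation} follows. Theorem~\ref{theorem:quot} is proved in Section~\ref{section:quot}.

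\subsection*{Conventions and Notations}
Sheaves and cohomology have coefficients in $\BoQ$, and functors are derived. The cohomology sheaves $\CH^q$ and the truncations $\tau_{\leq q}$ refer to the standard t-structure, not the perverse one. Brackets are supercommutators. In an ordered monomial, $\lambda$ runs through a homogeneous basis and odd factors are not repeated. Zero-dimensional sheaves are also called sheaves of finite length, and a subscript $n$ denotes the part of length $n$.

\section{The CoHA of a Calabi--Yau threefold and its sheafification}\label{section:coha}

\subsection{The Donaldson--Thomas sheaves}
Let $V_n$ be the vector bundle on $\FM_n$ with fibre $\HO^0(F)$ at a sheaf $F$, and let $R_n$ be its frame bundle. Then $R_n$ is a scheme and $\FM_n=R_n/\mathrm{GL}_n$. The support cycle defines the good moduli space morphism $p\colon\FM_n\to S^nX$ to the symmetric power. We put $SX=\bigsqcup_nS^nX$.

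The stack $\FM_n$ is the truncation of a $(-1)$-shifted symplectic stack \cite{PTVV,BD}. It is therefore a d-critical stack, and an orientation, that is, a square root of $K_n=\det\mathrm{RHom}(F,F)$, determines a Verdier self-dual perverse sheaf $\varphi_n$ \cite{BBDJS,BBBBJ}. If $f$ is the function of a critical chart of $R_n$, then the pullback of $\varphi_n[n^2]$ to $R_n$ is locally isomorphic, in the analytic topology, to the perverse sheaf of vanishing cycles of $f$. On the smooth locus of $\FM_n$, the sheaf $\varphi_n$ is a shifted local system of rank one.

The product requires \emph{strong orientation data}: orientations of all the $\FM_n$, compatible with direct sums in an associative way. We fix any such data for which
\[
 \varphi_1=\BoQ_{\FM_1}[2].
\]
This normalization is automatic if $\HO^1(X,\mathbf{Z}/2)=0$.

Such data exist. Since the Euler form vanishes, the stabilizers of closed points act trivially on the fibres of $K_n$ and of the line bundle $\det\mathrm{RHom}(F',F'')$ on $\FM_m\times\FM_n$. Both therefore descend to the good moduli spaces \cite[Theorem~10.3]{Alp}. These spaces are normal, and the cycles with a repeated point have codimension three. Away from such cycles the second bundle is canonically trivial and $K_n$ is the norm of $K_1$, and these identifications extend everywhere. The norms of the natural square root $K_X$ of $K_1$ are thus orientations compatible with direct sums. The failure of associativity is a $3$-cocycle on the monoid $\BoN$ with values in $\{\pm1\}$, and every such cocycle is a coboundary.

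\subsection{The product}\label{subsection:product}
Let $\FF_{m,n}$ be the stack of exact sequences $0\to F'\to F\to F''\to0$ with $F'$ of length $m$ and $F''$ of length $n$. It has morphisms
\[
 \FM_m\times\FM_n\xleftarrow{\ \gr\ }\FF_{m,n}\xrightarrow{\ \ev\ }\FM_{m+n},
\]
and $\ev$ is proper. The main theorem of \cite{KPS} provides isomorphisms
\begin{equation}\label{equation:zeta}
 \zeta_{m,n}\colon\varphi_m\boxtimes\varphi_n\cong\gr_*\ev^!\varphi_{m+n}
\end{equation}
that are unital and associative. No shift occurs, because the Euler form vanishes. We use nothing else about them.

The sum of cycles $\oplus\colon S^mX\times S^nX\to S^{m+n}X$ is finite. Hence $\mathcal{F}\boxdot\mathcal{G}=\oplus_*(\mathcal{F}\boxtimes\mathcal{G})$ is a symmetric monoidal structure on complexes over $SX$ that is exact for the standard t-structure. The \emph{sheafified CoHA} is $\SA=\bigoplus_n\SA_n$, where $\SA_n=p_*\varphi_n$. Its product
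\[
 \mult\colon\SA_m\boxdot\SA_n\cong p_*\ev_*\ev^!\varphi_{m+n}\longrightarrow\SA_{m+n}
\]
is given by \eqref{equation:zeta} and the counit of adjunction. Taking cohomology gives the algebras
\[
 \CA_X=\HO^*(SX,\SA),\qquad\CA^Z_X=\HO^*_{SZ}(SX,\SA).
\]
The following properties are immediate from this description.

\begin{enumerate}
\item[(P1)] The ring $\HO^*(\FM_n)$ acts on $\SA_n$. If $\ev^*P=\gr^*P'$, then $P\circ\mult=\mult\circ P'$.
\item[(P2)] Over the open set of pairs of disjoint cycles in $S^mX\times S^nX$, the map $\oplus$ is \'etale, $\gr$ is an isomorphism, and $\ev$ is the base change of $\oplus$. Over this set, the morphism $\SA_m\boxtimes\SA_n\to\oplus^!\SA_{m+n}$ adjoint to $\mult$ is therefore an isomorphism. It is the pushforward of an isomorphism of sheaves on an open substack of $\FM_m\times\FM_n$, so it is linear over $\HO^*(\FM_m\times\FM_n)$.
\item[(P3)] Let $\gr$ and $\ev$ also denote the morphisms from the stack of complete flags of subsheaves to $\FM_1^n$ and $\FM_n$. By base change, the $n$-fold product $\SA_1^{\boxdot n}\to\SA_n$ is given by an isomorphism $\varphi_1^{\boxtimes n}\cong\gr_*\ev^!\varphi_n$ followed by the counit.
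\end{enumerate}

\subsection{The case of $\BoA^3$}\label{subsection:A3}
For $X=\BoA^3$, the scheme $R_n$ is the critical locus of $W=\mathrm{Tr}(A_1[A_2,A_3])$ on $\mathfrak{gl}_n^3$. The product of \cite{KS} on the vanishing cycle cohomology of $W$ has the form described above, since vanishing cycles commute with hyperbolic localization (see \cite{Ric,KPS}). Dimensional reduction identifies it with the product of the CoHA of $\BoA^2$, up to signs that depend only on the lengths \cite[Appendix]{ReSo}. Davison's theorem \cite{Dav22} thus takes the following form.

\begin{theorem}[Davison]\label{theorem:davison}
The Kontsevich--Soibelman CoHA of $\BoA^3$ is isomorphic to $\BoU(\Fw)$, with $u^a$ corresponding to $w_{1,a}$.
\end{theorem}

The Lie algebra $\Fw$ is generated in length one, since $[w_{1,0},w_{n,a+1}]=-(a+1)w_{n+1,a}$.

\section{The cohomology sheaves of the sheafified CoHA}\label{section:local}

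\subsection{Stalks on the small diagonal}
Fix $x\in X$. The product of $\SA$ makes
\[
 A_x=\bigoplus_{n\geq0}\CH^*(\SA_n)_{n[x]}
\]
an associative algebra, whose part of length one is $\BoQ[u]$. Let $G=\mathrm{GL}_n$, let $G_c$ be the unitary group and $T_c$ its diagonal torus. Let $o\in R_n$ be the $G$-fixed point given by $\mathcal{O}_x^{\oplus n}$.

\begin{lemma}\label{lemma:contraction}
For a constructible complex $\mathcal{K}$ on $\FM_n$, restriction to $o$ gives an isomorphism $\CH^*(p_*\mathcal{K})_{n[x]}\cong\HO^*_{G_c}(\{o\},\mathcal{K})$.
\end{lemma}

\begin{proof}
We may assume that $X$ is affine, and embed $R_n$ in a representation of $G$ with $o$ at the origin. Choose a $G_c$-invariant Hermitian norm. For a compact neighbourhood $C$ of $n[x]$, let $R_C$ be its preimage in $R_n$. By Kempf--Ness theory, the set of points at which $\|v\|^2$ is critical along the $G$-orbit is proper over $S^nX$, and its fibre over $n[x]$ is $\{o\}$. Given a closed ball $B$ around $o$, the points of this set that lie in $R_C$ are therefore interior to $B$ when $C$ is small.

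The microsupport of the equivariant complex $\mathcal{K}|_{R_C}$, extended by zero, annihilates the tangent spaces to the orbits. The microlocal Morse lemma \cite[Section~5.4]{KaSc}, applied to $\|v\|^2$, gives $\HO^*(R_C,\mathcal{K})\cong\HO^*(R_C\cap B,\mathcal{K})$. The same then holds in $G_c$-equivariant cohomology. The sets $R_C\cap B$ form a basis of neighbourhoods of $o$, and the lemma follows by passing to the limit.
\end{proof}

Let $R_n^+\subseteq R_n$ be the locus where the standard flag of $\BoC^n$ consists of subsheaves. For projective $X$, a local comparison with $\BoA^3$ is proved in \cite{RiSa}. The version we need holds for any d-critical structure on $\FM_n$, and follows from Moser's path method.

\begin{lemma}\label{lemma:normal-form}
There is a $G_c$-equivariant isomorphism of analytic germs $(R_n,o)\cong(\mathrm{Crit}(W),0)$ that sends $R_n^+$ to the locus of upper triangular triples, and under which the pullback of $\varphi_n[n^2]$ is equivariantly isomorphic to the perverse sheaf of vanishing cycles of $W$.
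\end{lemma}

\begin{proof}
The case $n=1$ is clear, so let $n\geq2$. Let $\Fm$ be the maximal ideal of the ring of holomorphic germs on $(\mathfrak{gl}_n^3,0)$. Let $J$ be the Jacobian ideal of $W$, which is generated by the entries of the commutators $[A_i,A_j]$. \'Etale coordinates at $x$ identify $(R_n,o)$ with the germ defined by $J$, equivariantly and compatibly with flags.

The d-critical structure is given by a $G_c$-invariant class modulo $J^2$. By averaging, we represent it by an invariant germ $f\in\Fm$. Since $J\subseteq\Fm^2$, the space $\mathfrak{gl}_n^3$ is the Zariski tangent space of $R_n$ at $o$. By \cite[Proposition~2.7]{Joy}, $f$ then defines a critical chart. In particular its Jacobian ideal is $J$.

It follows that $f=f_3+h$, with $f_3$ a cubic form and $h\in\Fm^4$. The ideal $J$ is generated by quadratic forms, so it contains the partial derivatives of each homogeneous component of $f$. By Euler's identity it contains each component. Hence
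\[
 f_3\in J,\qquad h\in\Fm^2J,\qquad\partial_ih\in\Fm J .
\]
The quadratic generators of $J$ span three copies of $\mathfrak{sl}_n$. The invariant cubic forms in $J$ are therefore combinations of the $\mathrm{Tr}(A_i[A_j,A_k])$, and so $f_3=cW$ for a scalar $c$. We have $c\neq0$, as otherwise $J\subseteq\Fm J$.

Put $f_t=cW+th$ for $t\in[0,1]$. We can write $\partial_if_t=c\sum_j(\delta_{ij}+tM_{ij})\partial_jW$ with $M_{ij}\in\Fm$. The matrix $1+tM$ is invertible on a neighbourhood of $0$ independent of $t$. So there are holomorphic vector fields $v_t$, vanishing to order two at $0$ and depending smoothly on $t$, with $v_t(f_t)=-h$. We average them over $G_c$. Their flow $\Phi_t$ is equivariant and satisfies $f_t\circ\Phi_t=cW$. Composing $\Phi_1$ with a dilation, we obtain an equivariant biholomorphic germ $\Phi$ with $f\circ\Phi=W$.

The homogeneous components of $\Phi$ and of $\Phi^{-1}$ are $G$-equivariant polynomial maps. They preserve the space of upper triangular triples, which is the attracting set of a cocharacter. Thus $\Phi$ gives the required isomorphism of germs and of perverse sheaves. The latter is equivariant because $G_c$ is connected.
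\end{proof}

\begin{proposition}\label{proposition:stalk}
There is an isomorphism of algebras $A_x\cong\BoU(\Fw)$ sending $u^a$ to $w_{1,a}$.
\end{proposition}

\begin{proof}
By (P3) and Lemma~\ref{lemma:contraction}, the $n$-fold product of $A_x$ is a composition
\[
 \BoQ[u_1,\dots,u_n]\xrightarrow{\ \sim\ }\HO^*_{G_c}(\{o\},\ev_*\ev^!\varphi_n)\longrightarrow\HO^*_{G_c}(\{o\},\varphi_n).
\]
The first arrow is a homogeneous isomorphism of $\BoQ[u_1,\dots,u_n]$-modules, where $u_i$ is the first Chern class of the $i$th graded piece of the flag. Such an isomorphism is unique up to a scalar. The second arrow, and the module structure of its source, depend only on the germs at $o$ of the sheaf $\varphi_n$ and of the proper map $G_c\times^{T_c}R_n^+\to R_n$.

By Lemma~\ref{lemma:normal-form}, this composition has the same kernel and cokernel as its analogue at the origin for the algebra of Section~\ref{subsection:A3}. For that algebra the stalk at the origin is the whole CoHA, since $W$ is homogeneous. Theorem~\ref{theorem:davison} now shows that the tensor algebra of $\BoQ[u]$ maps onto $A_x$, with the same kernel as its map onto $\BoU(\Fw)$.
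\end{proof}

\subsection{Sheaves of length two}\label{subsection:length-two}
Let $\FM_2^\circ\subseteq\FM_2$ be the open substack of sheaves that are line bundles on a subscheme of length two. It is a gerbe over $\Hilb^2(X)$, and it is smooth of dimension $4$. A quotient of length one of such a sheaf is determined by a point of the subscheme. The universal subscheme is the blow-up $\widetilde X$ of $X\times X$ along $\Delta$, so
\[
 \FF^\circ\coloneqq\ev^{-1}(\FM_2^\circ)=\FM_2^\circ\times_{\Hilb^2(X)}\widetilde X .
\]
This stack is smooth and connected, and $\ev\colon\FF^\circ\to\FM_2^\circ$ is a double cover. Its involution $\sigma$ restricts to the identity on the exceptional divisor $D$. We regard elements of $H^{\otimes2}[u_1,u_2]$ as classes on $\FF^\circ$ by pulling them back along $\gr$.

\begin{lemma}\label{lemma:length-two}
\begin{enumerate}
\item The class $\eta=u_1-u_2+D$ satisfies $\sigma^*\eta=-\eta$ and $D\eta=0$.
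\item The restriction of $\ev^*\varphi_2$ to $\FF^\circ$ can be identified with $\BoQ[4]$ in such a way that the pullback $\rho\colon\CA_{X,2}\to\HO^{*+4}(\FF^\circ)$ satisfies
\[
 \rho(\mult(\alpha))=\alpha+\sigma^*\alpha .
\]
The same formula holds over every analytic open subset of $S^2X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L_1\subseteq V_2$ and $L_2=V_2/L_1$ be the tautological line bundles on $\FF^\circ$. Locally the subscheme is $\mathrm{Spec}\,\BoC[t]/((t-t_1)(t-t_2))$, the quotient $L_2$ is evaluation at $t_2$, and $\sigma^*L_1$ is spanned by $t-t_1$. The map $\sigma^*L_1\to L_2$ is thus multiplication by the equation $t_2-t_1$ of $D$. Hence $\sigma^*u_1=u_2-D$ and $\sigma^*u_2=u_1+D$, which gives $\sigma^*\eta=-\eta$. As $\sigma$ is the identity on $D$, we get $\eta|_D=0$ and so $D\eta=0$.

On $\FM_2^\circ$ we have $\varphi_2=\mathcal{L}[4]$ for a local system $\mathcal{L}$ of rank one, and $\ev^!\mathcal{L}=\ev^*\mathcal{L}$ because both stacks are smooth of the same dimension. The class $\zeta_{1,1}(1)$ restricts to a section $s$ of $\ev^*\mathcal{L}$. It is nonzero away from $D$, where $\gr$ is an isomorphism, so it trivializes $\ev^*\mathcal{L}$. The sections $s$ and $\sigma^*s$ agree on $D$, hence everywhere. The restriction of $\mult(\alpha)$ to $\FM_2^\circ$ is $\ev_*(\alpha s)$, and the formula follows from $\ev^*\ev_*=1+\sigma^*$.
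\end{proof}

\subsection{The cohomology sheaves}
Let $\delta_n\colon X\to S^nX$ be the small diagonal and $\SD_n=\delta_{n*}\BoQ_X$. We have $\SD_m\boxdot\SD_n=g_*\BoQ_{X\times X}$ for the finite map $g(x,x')=m[x]+n[x']$. Restriction to the diagonal gives a surjection of sheaves
\[
 \mathrm{res}\colon\SD_m\boxdot\SD_n\longrightarrow\SD_{m+n}.
\]
Together with the bracket of $\Fw$, it makes $\SL=\bigoplus_{n\geq1}\SD_n\otimes\Fw_n$ a Lie algebra in the abelian category of graded sheaves on $SX$, with respect to $\boxdot$.

\begin{proposition}\label{proposition:sheaves}
There is an isomorphism of algebras $\CH^*(\SA)\cong\BoU(\SL)$ sending $u^a$ to $w_{1,a}$. Under it, the classes $c_1(V_n)$ act by the derivation $w_{n,a}\mapsto n\,w_{n,a+1}$.
\end{proposition}

\begin{proof}
Both algebras receive a morphism from the tensor algebra of $\SL_1=\CH^*(\SA_1)$. We check on stalks that these two morphisms are surjective and have the same kernel.

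The direct sum of all stalks is an exact symmetric monoidal functor. It sends $\BoU(\SL)$ to $\BoU(\bigoplus_{x\in X}\Fw)$, and it sends $\CH^*(\SA)$ to an algebra containing each $A_x$. By (P2), for distinct points $x_1,\dots,x_k$, multiplication identifies $\bigotimes_i(A_{x_i})_{n_i}$ with the stalk at $\sum_in_i[x_i]$. For $x\neq x'$, the elements of length one of $A_x$ and $A_{x'}$ commute by Lemma~\ref{lemma:length-two}(2), since $\rho$ is injective over a small neighbourhood of $[x]+[x']$. By Proposition~\ref{proposition:stalk} these elements generate, so the $A_x$ are mutually commuting copies of $\BoU(\Fw)$. This proves the first assertion.

By (P1), the classes $c_1(V_n)$ act by a derivation, which sends $u^a$ to $u^{a+1}$. The formula in the statement defines a derivation with the same values on the generators.
\end{proof}

\section{The PBW theorem and the nilpotent CoHAs}\label{section:pbw}

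We now lift the generators of $\CH^*(\SA)$ to the derived category. We call a morphism $\xi\colon\SD_n\to\SA_n[d]$, with $d$ even, a \emph{field} of length $n$ and degree $d$. Equivalently, $\xi\in\HO^d(X,\delta_n^!\SA_n)$. For every closed $Z\subseteq X$, a field induces a linear map
\[
 \HO^*_Z(X)\longrightarrow\CA^Z_X,\qquad\lambda\longmapsto\xi(\lambda).
\]
The commutator of two fields $\xi,\xi'$ of lengths $m,n$ is a morphism from $\SD_m\boxdot\SD_n$ to a shift of $\SA_{m+n}$. We call it \emph{local} if it equals $\gamma\circ\mathrm{res}$ for some field $\gamma$. In that case
\begin{equation}\label{equation:local}
 [\xi(\lambda),\xi'(\mu)]=\gamma(\lambda\mu)\qquad\text{for all }\lambda,\mu\in\HO^*_Z(X).
\end{equation}
By adjunction, the commutator is a class in $\HO^*(X\times X,g^!\SA_{m+n})$. It is local if and only if this class vanishes on $U=(X\times X)\setminus\Delta$.

\begin{proposition}\label{proposition:fields}
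There are fields $\beta_n$ of length $n$ and degree $-2$, for $n\geq1$, that induce the inclusions $\SD_n\otimes w_{n,0}\to\BoU(\SL)$ on cohomology sheaves. With $\beta_{n,a}=(c_1(V_n)/n)^a\beta_n$, they have the following properties.
\begin{enumerate}
\item The symmetrized products of the $\beta_{n,a}$ give an isomorphism $\Sym_{\boxdot}(\SL)\cong\SA$, where $\SL$ is viewed as a complex with zero differential.
\item The complex $\delta_n^!\SA_n$ lies in degrees $\geq-2$, and the natural map $\CH^{-2}(\delta_n^!\SA_n)\to\CH^{-2}(\delta_n^*\SA_n)$ is injective.
\item The commutator $[P\beta_m,P'\beta_n]$ is local for all even classes $P\in\HO^*(\FM_m)$ and $P'\in\HO^*(\FM_n)$.
\item We have $[\beta_{1,1},\beta_n]=n\,\beta_{n+1}\circ\mathrm{res}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\beta_1$ be the inclusion of the summand $u^0$ in $\SA_1=\BoQ_X[2]\otimes\BoQ[u]$. Suppose that $\beta_1,\dots,\beta_N$ have been constructed. We prove (1) and (2) in lengths at most $N$ and (3) for $m,n\leq N$, and then we construct $\beta_{N+1}$.

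By Proposition~\ref{proposition:sheaves}, $\beta_{n,a}$ induces the inclusion of $\SD_n\otimes w_{n,a}$. On cohomology sheaves, the morphism in (1) is therefore the symmetrization map $\Sym_{\boxdot}(\SL)\to\BoU(\SL)$. It is an isomorphism by the classical PBW theorem, applied on stalks.

By (1), $\SA_n$ is the direct sum of $\SD_n\otimes\Fw_n$ and of summands of complexes $h_*\BoQ_{X^k}[2k-2a]$. Here $k\geq2$, $a\geq0$, and $h$ is a finite map of the form $(x_i)\mapsto\sum_in_i[x_i]$. The preimage of $\delta_n(X)$ under $h$ is the small diagonal of $X^k$, which has codimension $3(k-1)$. By base change, $\delta_n^!$ sends such a complex into degree
\[
 6(k-1)-2k+2a\geq2 .
\]
This proves (2).

For (3), property (P2) identifies $g^!\SA_{m+n}$ with $\delta_m^!\SA_m\boxtimes\delta_n^!\SA_n$ over $U$, and similarly for $g^*$. By (2), this complex lies in degrees $\geq-4$, and we have an injection
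\[
 \HO^{-4}(U,g^!\SA_{m+n})=\HO^0\bigl(U,\CH^{-4}(g^!\SA_{m+n})\bigr)\hookrightarrow\HO^0\bigl(U,\CH^{-4}(g^*\SA_{m+n})\bigr).
\]
The image of $[\beta_m,\beta_n]|_U$ has as its value at $(x,x')$ the commutator of $w_{m,0}\in A_x$ and $w_{n,0}\in A_{x'}$, which is zero. So $[\beta_m,\beta_n]|_U=0$. By the linearity in (P2), applied to the products in both orders,
\[
 [P\beta_m,P'\beta_n]|_U=(P\boxtimes P')\cdot[\beta_m,\beta_n]|_U=0 .
\]

In particular $[\beta_{1,1},\beta_N]$ is local, and we choose $\beta_{N+1}$ so that (4) holds. It induces the required map on cohomology sheaves, because $[w_{1,1},w_{N,0}]=Nw_{N+1,0}$ and $\mathrm{res}$ is surjective.
\end{proof}

Part (1) is the form that cohomological integrality \cite{BDIKP} takes in this situation. The information on the product is carried by Proposition~\ref{proposition:sheaves} and by parts (3) and (4).

\begin{proof}[Proof of Theorem~\ref{theorem:nilpotent}]
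Let $F_q\subseteq\CA_X^Z$ be the image of $\HO^*_{SZ}(SX,\tau_{\leq q}\SA)$. This filtration is exhaustive and is bounded below in each length. It is multiplicative because $\boxdot$ is exact. By Proposition~\ref{proposition:fields}(1), $\SA$ is the direct sum of its shifted cohomology sheaves. We therefore have isomorphisms of algebras
\[
 \Gr\,\CA_X^Z\cong\HO^*_{SZ}(SX,\CH^*(\SA))\cong\HO^*_{SZ}(SX,\BoU(\SL)).
\]
The functor $\HO^*_{SZ}(SX,-)$ is symmetric monoidal by the K\"unneth formula, and it sends $\SL$ to the Lie superalgebra $\Fw\otimes\HO^*_Z(X)$. This gives a morphism from $\BoU(\Fw\otimes\HO^*_Z(X))$ to the right-hand side. It is bijective, since symmetrization identifies both sides with $\Sym(\Fw\otimes\HO^*_Z(X))$. The symbol of $\beta_{n,a}(\lambda)$ is $w_{n,a}\otimes\lambda$.

The elements $\beta_{n,a}(\lambda)$ thus generate $\CA^Z_X$. If the cup product on $\HO^*_Z(X)$ is zero, they supercommute by Proposition~\ref{proposition:fields}(3) and \eqref{equation:local}. If $\lambda\mu\neq0$, then $[\beta_{1,1}(\lambda),\beta_1(\mu)]=\beta_2(\lambda\mu)\neq0$.
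\end{proof}

\section{The defining relations}\label{section:relations}

In this section $T_a(\lambda)$ denotes the element $\lambda u^a=\beta_{1,a}(\lambda)$ of $\CA_X$, and
\[
 \mult\colon H^{\otimes n}[u_1,\dots,u_n]\longrightarrow\CA_{X,n}
\]
is the $n$-fold product. For $\nu\in H$, let $\bar\nu\in H^{\otimes n}$ be the average of the pullbacks of $\nu$ from the $n$ factors. The classes $\bar\nu$ come from $S^nX$, and the symmetric polynomials in the $u_i$ are polynomials in the Chern classes of $V_n$. By (P1), $\mult$ is linear over all these classes. In particular they preserve its kernel.

\begin{lemma}\label{lemma:cubic}
In $\CA_X$, the element $[T_b(\mu),T_c(\nu)]$ depends on $\mu,\nu$ only through $\mu\nu$, and $[T_a(\lambda),[T_b(\mu),T_c(\nu)]]$ depends on $\lambda,\mu,\nu$ only through $\lambda\mu\nu$. The relations \eqref{R1} and \eqref{R3} hold.
\end{lemma}

\begin{proof}
By Proposition~\ref{proposition:fields}(2), every field of degree $-4$ is zero. The commutators $[\beta_m,\beta_n]$ are local and have degree $-4$, so
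\begin{equation}\label{equation:bps-commute}
 [\beta_m,\beta_n]=0 .
\end{equation}
Write $u_1^bu_2^c=P_0+P_1u_1$ with $P_0,P_1$ symmetric. Then
\[
 [\beta_{1,b},\beta_{1,c}]=P_0[\beta_1,\beta_1]+P_1[\beta_{1,1},\beta_1]=P_1\beta_2\circ\mathrm{res}.
\]
Hence $[T_b(\mu),T_c(\nu)]=(P_1\beta_2)(\mu\nu)$, which gives \eqref{R1}. The assertion on triple brackets follows, because $[\beta_{1,a},P_1\beta_2]$ is local.

By \eqref{equation:bps-commute}, we have $[T_0(1),[T_0(1),T_1(1)]]=-[\beta_1(1),\beta_2(1)]=0$. We multiply this identity by
\[
 \overline{\lambda\mu\nu}\cdot\sum_{\pi\in S_3}u_1^{a_{\pi(1)}}u_2^{a_{\pi(2)}}u_3^{a_{\pi(3)}} .
\]
This class is symmetric, so multiplication by it commutes with forming the triple bracket. As triple brackets depend only on the product of their three classes, the result is \eqref{R3}.
\end{proof}

\begin{lemma}\label{lemma:quadratic}
Put $y=u_1-u_2$. Then $\mult(y^3+\bar c_2\,y+\Delta)=0$, and the relation \eqref{R2} holds in $\CA_X$.
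\end{lemma}

\begin{proof}
Let $\theta=\mult(y^3+\bar c_2\,y+\Delta)$. We use the notation of Section~\ref{subsection:length-two}, and first show that $\rho(\theta)=0$. Since $y=\eta-D$, Lemma~\ref{lemma:length-two} gives
\[
 \rho(\mult(y))=-2D,\qquad\rho(\mult(y^3))=(\eta-D)^3+(-\eta-D)^3=-2D^3 .
\]
The normal bundle of the diagonal is $T_X$. By the key formula for blow-ups \cite[Proposition~6.7(a)]{Ful}, the pullback of $\Delta$ to $\widetilde X$ is the pushforward from $D$ of $c_2(T_X/\mathcal{O}_D(D))$. As $c_1(T_X)=0$, this reads
\[
 \Delta=D^3+\bar c_2\,D .
\]
Therefore $\rho(\theta)=-2D^3-2\bar c_2D+2\Delta=0$.

Next we show that this forces $\theta=0$. Put $v=u_1+u_2$. By Proposition~\ref{proposition:fields}(4), we have $\beta_2(\nu)=\mult(\bar\nu y)$. By part (1) of that proposition we can then write
\[
 \theta=\mult\Bigl(\alpha+\sum_j\bar\nu_j\,v^j\,y\Bigr),
\]
where $\nu_j\in H$ and $\alpha\in H^{\otimes2}[u_1,u_2]$ is symmetric of degree $6$. On $\FF^\circ\setminus D=U\times\mathrm{B}(\BoC^*)^2$, the class $\rho(\theta)$ restricts to $2\alpha$, so $\alpha$ vanishes there. The kernel of $\HO^k(X\times X)\to\HO^k(U)$ is zero for $k<6$ and is spanned by $\Delta$ for $k=6$. Hence $\alpha\in\BoQ\Delta$, and
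\[
 0=\tfrac12\rho(\theta)=\alpha-\sum_j\bar\nu_j\,D\,v^j .
\]
We pull this equality back along the morphism $\widetilde X\times\mathrm{B}\BoC^*\to\FF^\circ$ given by the structure sheaf of the subscheme tensored with a line. The cohomology of the source is the polynomial ring $\HO^*(\widetilde X)[v]$. The blow-up formula
\[
 \HO^*(\widetilde X)=\HO^*(X\times X)\oplus H\cdot D\oplus H\cdot D^2,
\]
in which the last two summands are copies of $H$, shows that $\alpha$ and all the $\nu_j$ vanish. So $\theta=0$.

Finally, we multiply by $\overline{\lambda\mu}\,(u_1^au_2^b+u_1^bu_2^a)$. The antisymmetric class $y^3+\bar c_2y$ contributes commutators, which by \eqref{R1} are those of \eqref{R2}. The class $\Delta$ contributes $\{T_a,T_b\}(\Delta_*(\lambda\mu))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:presentation}]
Lemmas~\ref{lemma:cubic} and~\ref{lemma:quadratic} give a morphism $W^+(X)\to\CA_X$. We filter $W^+(X)$ by placing $T_a(\lambda)$ in filtration degree $2a-2$, whatever the degree of $\lambda$. The morphism then respects the filtrations, the one on $\CA_X$ being that of Theorem~\ref{theorem:nilpotent}.

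The relations \eqref{R1} and \eqref{R3} are homogeneous for this filtration, and the leading part of \eqref{R2} is its first line. By Proposition~\ref{proposition:lie}, these leading relations define $\Fw\otimes H$. We obtain morphisms
\[
 \BoU(\Fw\otimes H)\twoheadrightarrow\Gr\,W^+(X)\longrightarrow\Gr\,\CA_X\cong\BoU(\Fw\otimes H).
\]
Their composition fixes the generators $w_{1,a}\otimes\lambda$, so it is the identity. Hence $\Gr\,W^+(X)\to\Gr\,\CA_X$ is bijective. Both filtrations are exhaustive and are bounded below in each length, so $W^+(X)\to\CA_X$ is bijective.
\end{proof}

\section{The cohomology of Hilbert and Quot schemes}\label{section:quot}

We follow the strategy used by Franzen \cite{Fra} for noncommutative Hilbert schemes. The long exact sequences are split here by a dimension count based on Theorem~\ref{theorem:nilpotent}.

\begin{proof}[Proof of Theorem~\ref{theorem:quot}]
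Let $\pi\colon\FT_n\to\FM_n$ be the vector bundle of rank $nr$ with fibre $\Hom(E,F)$. Let $\epsilon\colon\CA_X\to\CA_X$ be multiplication by its Euler class. By (P1), $\epsilon$ is an algebra morphism, and
\[
 \epsilon(T_a(\lambda))=\sum_{i=0}^r(-1)^iT_{a+r-i}(c_i(E)\lambda).
\]
In length $n$, the map $\epsilon$ sends $F_q$ into $F_{q+2nr}$. On $\Gr\,\CA_X$ it induces the morphism given by
\[
 w_{n,a}\otimes\lambda\longmapsto w_{n,a+nr}\otimes\lambda,
\]
since this formula defines an endomorphism of $\Fw\otimes H$ and is correct for $n=1$.

Let $M$ be the span of the ordered monomials in the $\beta_{n,a}(\lambda)$ with $a<nr$. By the PBW theorem, the map $M\otimes\CA_X\to\CA_X$, $\alpha\otimes\alpha'\mapsto\alpha\,\epsilon(\alpha')$, is bijective. Let $I$ be the left ideal generated by the $\epsilon(\CA_{X,n})$ with $n>0$. Then $\CA_X=M\oplus I$, and
\begin{equation}\label{equation:ideal}
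 I_n\cong\bigoplus_{k<n}M_k\otimes\CA_{X,n-k}[-2r(n-k)].
\end{equation}
Since $\CA_X$ is generated in length one, $I$ is the ideal in the statement.

The scheme $Q_n=\Quot^n(E)$ is open in $\FT_n$. We show by induction on $n$ that the restriction
\[
 \CA_{X,n}=\HO^*(\FT_n,\pi^*\varphi_n)\longrightarrow\HO^*(Q_n,\pi^*\varphi_n)
\]
is surjective with kernel $I_n$. The case $n=0$ is trivial.

The complement of $Q_n$ is stratified by the loci $\FS_k$, for $k<n$, where the image of $E\to F$ has length $k$. Let $\widetilde\FS_k$ be the vector bundle over $\FF_{k,n-k}$ with fibre $\Hom(E,F')$. The morphism $\iota\colon\widetilde\FS_k\to\FT_n$ is proper, and its image is disjoint from $Q_n$. The preimage of $\FS_k$ is the open locus where $E\to F'$ is surjective, and it maps isomorphically onto $\FS_k$, up to nilpotents.

The stack $\widetilde\FS_k$ is a subbundle of $\ev^*\FT_n$, with quotient $\Hom(E,F'')$. So $\iota^!\pi^*\varphi_n$ is the pullback of $\ev^!\varphi_n[-2r(n-k)]$. By \eqref{equation:zeta} and smooth base change,
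\begin{align*}
 \HO^*(\widetilde\FS_k,\iota^!\pi^*\varphi_n)&\cong\CA_{X,k}\otimes\CA_{X,n-k}[-2r(n-k)],\\
 \HO^*_{\FS_k}(\FT_n,\pi^*\varphi_n)&\cong\HO^*(Q_k,\pi^*\varphi_k)\otimes\CA_{X,n-k}[-2r(n-k)],
\end{align*}
and the pushforward from the first space to $\CA_{X,n}$ is $\alpha\otimes\alpha'\mapsto\alpha\,\epsilon(\alpha')$.

Let $N$ be the cohomology of $\pi^*\varphi_n$ with supports in $\FT_n\setminus Q_n$. The first formula shows that the image of $N\to\CA_{X,n}$ contains $I_n$. The second formula, the induction hypothesis and \eqref{equation:ideal} show that $\dim N\leq\dim I_n<\infty$ in each degree. Hence $N\to\CA_{X,n}$ is injective with image $I_n$. The long exact sequence of cohomology with supports completes the induction, and proves the first two assertions.

Suppose now that $X$ is projective. Then $Q_n$ is projective and $\varphi_{E,n}$ is self-dual, so each $\BoV(E)_n$ carries a perfect pairing. Let $0\neq z\in\BoV(E)$, and let $z_n$ be its nonzero component of greatest length. Since $\BoV(E)$ is generated by $1\in\BoV(E)_0$, there is a word $\omega$ of length $n$ in the $T_a(\lambda)$ with $\langle\omega\cdot1,z_n\rangle\neq0$. The adjoint of $\omega$ sends $z$ to a nonzero multiple of $1$. So $z$ generates $\BoV(E)$.
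\end{proof}

\appendix

\section{A presentation of the current algebras of $\Fw$}

Presentations of this kind appear in \cite{Tsy,MMSV}. We include a direct proof of the one used above. Let $H$ be any unital graded-commutative $\BoQ$-algebra. Let $\Fl$ be the Lie superalgebra generated by elements $T_a(\lambda)$, linear in $\lambda$, subject to \eqref{R1}, \eqref{R3} and the vanishing of the first line of \eqref{R2}. We write $w_{n,a}(\lambda)=w_{n,a}\otimes\lambda$.

\begin{proposition}\label{proposition:lie}
The assignment $T_a(\lambda)\mapsto w_{1,a}(\lambda)$ defines an isomorphism $\Fl\cong\Fw\otimes H$.
\end{proposition}

\begin{proof}
The relations hold in $\Fw\otimes H$ by direct computation, and the resulting morphism is surjective. We prove injectivity by induction on the length $n$, the case $n=1$ being clear.

Let $n=2$. By \eqref{R1}, the bracket $[T_a(\lambda),T_b(\mu)]$ depends only on $a$, $b$ and $\lambda\mu$, and it is antisymmetric in $a,b$. For fixed $a+b$ its third differences vanish, so it is a polynomial of degree at most two in $a-b$. Being odd, it is proportional to $a-b$. This settles the case $n=2$.

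Let $n\geq3$, and identify $\Fl_m$ with $\Fw_m\otimes H$ for $m<n$. Fix $N\geq0$ and put
\[
 A_a(\lambda,\nu)=[w_{1,a}(\lambda),w_{n-1,N-a}(\nu)],\qquad0\leq a\leq N .
\]
As $N$ varies, these elements span $\Fl_n$. Put $k=n-2$. If $a+b+c=N+1$ and one of $\lambda,\mu$ equals $1$, the Jacobi identity gives
\begin{equation}\label{equation:jacobi}
 (a-b)[w_{2,a+b-1}(\lambda\mu),w_{k,c}(\nu)]=(bk-c)A_a(\lambda,\mu\nu)-(ak-c)A_b(\mu,\lambda\nu).
\end{equation}
Here and below, terms with an index out of range have coefficient zero. Taking $a=b=0$ gives $A_0(\lambda,\nu)=A_0(1,\lambda\nu)$. Taking $b=0$ and comparing the pairs $(\lambda,1)$ and $(1,\lambda)$ then gives $A_a(\lambda,\nu)=A_a(1,\lambda\nu)$ for all $a$.

We now fix $\nu$ and write
\[
 A_a=A_a(1,\nu),\qquad C_i(a)=[w_{i,a}(1),w_{n-i,N-a}(\nu)].
\]
Thus $C_1(a)=A_a$ and $C_{n-1}(0)=-A_N$. The image of $A_0$ in $\Fw\otimes H$ is $-Nw_{n,N-1}(\nu)$. It therefore suffices to show that $A_0=0$ when $N=0$, and that every $A_a$ is a multiple of $A_0$ when $N\geq1$. We write $\equiv$ for equality modulo $\BoQ A_0$.

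\emph{The case $n=3$.} The relation \eqref{R3} says that $A_{a_1}+A_{a_2}+A_{a_3}=0$ whenever $a_1+a_2+a_3=N$. For $N=0$ this gives $A_0=0$. For $N\geq1$ it gives $A_a+A_b\equiv A_{a+b}$ and $A_N\equiv0$, so that $A_a\equiv aA_1\equiv0$.

\emph{The case $n\geq4$, $N=0$.} Write $C_i=C_i(0)$. We apply $\ad\,w_{1,1}(1)$ to the relation $[w_{i,0}(1),w_{n-1-i,0}(\nu)]=0$ for $i=1,2$, and $\ad\,w_{2,1}(1)$ to the relation $[w_{1,0}(1),w_{n-3,0}(\nu)]=0$. This gives
\[
 C_2+(n-2)C_1=0,\qquad2C_3+(n-3)C_2=0,\qquad C_3+(n-3)C_1=0 .
\]
Hence $n(n-3)C_1=0$, and $A_0=C_1=0$.

\emph{The case $n\geq4$, $N\geq1$.} Applying $\ad\,w_{1,0}(1)$ to $[w_{i,a}(1),w_{n-1-i,N+1-a}(\nu)]$ gives
\[
 a\,C_{i+1}(a-1)+(N+1-a)\,C_i(a)\equiv0\qquad(1\leq i\leq n-2).
\]
So $C_i(0)\equiv0$ for $i\leq n-2$, and $A_a$ is congruent to a multiple of $C_{a+1}(0)$ for $a\leq\min(N,n-2)$. In particular $A_1\equiv0$, which settles the case $N=1$.

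Let $N\geq2$. The same argument shows that $A_2\equiv0$ if $n\geq5$, and that $A_2$ is congruent to a multiple of $A_N$ if $n=4$. For $3\leq a\leq N+1$ and $c=N+1-a$, we compare \eqref{equation:jacobi} for the indices $(a,0,c)$ and $(a-1,1,c)$, with $\lambda=\mu=1$. We obtain
\[
 -(a-2)\,c\,A_a\equiv a\,(k-c)\,A_{a-1}.
\]
For $a=N+1$ this reads $A_N\equiv0$, so $A_2\equiv0$ in all cases. For $3\leq a\leq N$ the coefficient on the left is nonzero, and $A_a\equiv0$ follows by induction on $a$.
\end{proof}

\begin{thebibliography}{BDIKP}

\bibitem[Alp]{Alp} J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier \textbf{63} (2013).

\bibitem[BBS]{BBS} K.~Behrend, J.~Bryan and B.~Szendr\H{o}i, \emph{Motivic degree zero Donaldson--Thomas invariants}, Invent. Math. \textbf{192} (2013).

\bibitem[BBBJ]{BBBBJ} O.~Ben-Bassat, C.~Brav, V.~Bussi and D.~Joyce, \emph{A `Darboux theorem' for shifted symplectic structures on derived Artin stacks, with applications}, Geom. Topol. \textbf{19} (2015).

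\bibitem[BBDJS]{BBDJS} C.~Brav, V.~Bussi, D.~Dupont, D.~Joyce and B.~Szendr\H{o}i, \emph{Symmetries and stabilization for sheaves of vanishing cycles}, J. Singul. \textbf{11} (2015).

\bibitem[BD]{BD} C.~Brav and T.~Dyckerhoff, \emph{Relative Calabi--Yau structures II: shifted Lagrangians in the moduli of objects}, Selecta Math. \textbf{27} (2021).

\bibitem[BDIKP]{BDIKP} C.~Bu, B.~Davison, A.~Ib\'a\~nez N\'u\~nez, T.~Kinjo and T.~P\u{a}durariu, \emph{Cohomology of symmetric stacks}, arXiv:2502.04253.

\bibitem[Dav22]{Dav22} B.~Davison, \emph{Affine BPS algebras, W algebras, and the cohomological Hall algebra of $\BoA^2$}, arXiv:2209.05971.

\bibitem[Dav26]{Dav26} B.~Davison, \emph{BPS cohomology in geometry and representation theory}, arXiv:2601.08004.

\bibitem[Fra]{Fra} H.~Franzen, \emph{On cohomology rings of non-commutative Hilbert schemes and CoHa-modules}, Math. Res. Lett. \textbf{23} (2016).

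\bibitem[Ful]{Ful} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[Gro]{Gro} I.~Grojnowski, \emph{Instantons and affine algebras I: the Hilbert scheme and vertex operators}, Math. Res. Lett. \textbf{3} (1996).

\bibitem[Hen]{Hen} L.~Hennecart, \emph{Commutativity of nilpotent cohomological Hall algebras of $\BoA^2$}, arXiv preprint, July 2026.

\bibitem[Joy]{Joy} D.~Joyce, \emph{A classical model for derived critical loci}, J. Differential Geom. \textbf{101} (2015).

\bibitem[KaSc]{KaSc} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[KPS]{KPS} T.~Kinjo, H.~Park and P.~Safronov, \emph{Cohomological Hall algebras for 3-Calabi--Yau categories}, arXiv:2406.12838.

\bibitem[KS]{KS} M.~Kontsevich and Y.~Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun. Number Theory Phys. \textbf{5} (2011).

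\bibitem[MMSV]{MMSV} A.~Mellit, A.~Minets, O.~Schiffmann and E.~Vasserot, \emph{Coherent sheaves on surfaces, COHAs and deformed $W_{1+\infty}$-algebras}, arXiv:2311.13415.

\bibitem[Nak]{Nak} H.~Nakajima, \emph{Heisenberg algebra and Hilbert schemes of points on projective surfaces}, Ann. of Math. \textbf{145} (1997).

\bibitem[PTVV]{PTVV} T.~Pantev, B.~To\"en, M.~Vaqui\'e and G.~Vezzosi, \emph{Shifted symplectic structures}, Publ. Math. IH\'ES \textbf{117} (2013).

\bibitem[RSYZ]{RSYZ} M.~Rap\v{c}\'ak, Y.~Soibelman, Y.~Yang and G.~Zhao, \emph{Cohomological Hall algebras, vertex algebras and instantons}, Comm. Math. Phys. \textbf{376} (2020).

\bibitem[ReSo]{ReSo} J.~Ren and Y.~Soibelman, \emph{Cohomological Hall algebras, semicanonical bases and Donaldson--Thomas invariants for 2-dimensional Calabi--Yau categories}, with an appendix by B.~Davison, Progr. Math. \textbf{324}, Birkh\"auser, 2017.

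\bibitem[Ric]{Ric} T.~Richarz, \emph{Spaces with $\mathbb{G}_m$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. \textbf{28} (2019).

\bibitem[RiSa]{RiSa} A.~T.~Ricolfi and M.~Savvas, \emph{The d-critical structure on the Quot scheme of points of a Calabi--Yau 3-fold}, arXiv:2106.16133.

\bibitem[SV]{SV} O.~Schiffmann and E.~Vasserot, \emph{Cherednik algebras, W-algebras and the equivariant cohomology of the moduli space of instantons on $\BoA^2$}, Publ. Math. IH\'ES \textbf{118} (2013).

\bibitem[Tsy]{Tsy} A.~Tsymbaliuk, \emph{The affine Yangian of $\mathfrak{gl}_1$ revisited}, Adv. Math. \textbf{304} (2017).

\end{thebibliography}

\end{document}
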